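\documentclass[letterpaper]{article}

\usepackage{amsmath,amsthm,amssymb,amsfonts,enumerate,mathrsfs}
\RequirePackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Nil}{\mathcal{N}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\A}{\mathcal{A}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SSupp}{SS}

\begin{document}

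\title{A Nullstellensatz for enveloping algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}

We prove that the associated variety of a finitely generated module over a reductive Lie algebra determines the nilpotent part of the associated variety of its annihilator. For a simple module, every component of the associated variety meets the nilpotent orbit of the primitive ideal. This was previously known for holonomic modules. It follows that singular support decides whether an arbitrary $\mathscr{D}$-module on the flag variety is killed by the big projective functor or by Whittaker averaging, as Dhillon and F{\ae}rgeman expected. It also follows that the nilpotent orbits of irreducible representations satisfy the constraints predicted by the orbit method, both for restriction to an arbitrary subalgebra and for the theta correspondence.

\end{abstract}

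\section{Introduction}

Fix a connected reductive group $G$ over an algebraically closed field $k$ of characteristic zero. Write $\g$ for its Lie algebra, $U$ for the enveloping algebra, $Z \subset U$ for the center, and $\Nil \subset \g^*$ for the nilpotent cone. A finitely generated $U$-module $M$ gives rise to two closed cones in $\g^*$. One is the associated variety $V(M)$, the support of $\gr M$. The other is $V(\Ann M)$, the common zero set of the symbols of the operators which kill $M$. The second cone is $G$-stable and contains the first. If $M$ is simple, then $V(\Ann M)$ is the closure of a single nilpotent orbit \cite{Jo}, which we denote by $\OO(M)$.

Campbell \cite{C} obtained the big projective module $\mathscr{P}_e$ of category $\mathscr{O}$ as the nearby cycles of a degenerating family of Whittaker sheaves, and thereby gave a geometric form to translation from the most singular block. Which modules do these objects detect? There is an algebraic answer. The projective functor attached to $\mathscr{P}_e$ kills a module $M$ with trivial central character exactly when $V(\Ann M)$ misses the regular orbit, and Whittaker averaging along the other nilpotent orbits is likewise governed by $V(\Ann M)$ \cite{DF}. In geometry one wants an answer in terms of singular support, that is, in terms of $V(M)$.

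We will prove that the two answers agree. For \emph{every} finitely generated $U$-module $M$ we have
\begin{equation}\label{main}
V(\Ann M) \cap \Nil = \overline{G \cdot (V(M) \cap \Nil)}.
\end{equation}
When $M$ has a central character this reads $V(\Ann M) = \overline{G \cdot V(M)}$. When $M$ is simple we show more, namely that each irreducible component of $V(M)$ meets $\OO(M)$.

Statements of this kind are classical for highest weight modules and Harish-Chandra modules (see \cite{BB}, \cite{Jo}, and Theorem 8.4 of \cite{V}), and Losev \cite{L3} treated holonomic modules. The holonomic case is one of the inputs to the theorem of F{\ae}rgeman and Raskin on the nonvanishing of geometric Whittaker coefficients \cite{FR}. In all these cases $V(M)$ meets each orbit in an isotropic subvariety, so the Gabber--Joseph inequality $2\dim V(M) \geq \dim V(\Ann M)$ (see Chapter 9 of \cite{KL}) forces $V(M)$ to meet an orbit of maximal dimension. For a general module the inequality leaves plenty of room for $V(M)$ to lie in the boundary. Dhillon and F{\ae}rgeman state the general case as an expectation, in the language of $\mathscr{D}$-modules on the flag variety, in Section 1.8 of \cite{DF}. We confirm it in Corollary \ref{flag}.

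Modules which are not holonomic arise naturally in branching problems. Let $\h \subset \g$ be any subalgebra. An $\h$-invariant functional on a simple module $\pi$ generates a module whose associated variety lies in $\h^{\perp}$, and so \eqref{main} gives
\[ \Hom_{\h}(\pi,k) \neq 0 \quad \Longrightarrow \quad \OO(\pi) \cap \h^{\perp} \neq \emptyset. \]
The orbit itself appears here, and not only its closure. Gourevitch and Sayag \cite{GS} proved this implication for spherical $\h$, and under certain weakenings of that hypothesis. We need no hypothesis on $\h$. In particular, for any pair of real reductive groups $H_{\mathbb{R}} \subset G_{\mathbb{R}}$ and irreducible representations with $\Hom_{H_{\mathbb{R}}}(\pi,\tau) \neq 0$, some element of $\OO(\pi)$ restricts to an element of $\OO(\tau)$. We also obtain the corresponding statements for models twisted by a Whittaker character and for the theta correspondence of every real dual pair. These are necessary conditions, and they concern complex orbits rather than real ones.

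The difficulty in \eqref{main} is the following. If a symbol vanishes on $V(M)$, then a power of the corresponding operator acts on $M$ with smaller order than expected, but this gives no evident reason for any operator to act by zero. We pass to the formal neighborhood of a general point of $V(M)$. There, by Losev's decomposition theorem, a finite $W$-algebra acts through matrices over a valued skew field. We attach a slope to this action, as one does to an irregular connection \cite{K}, and the slope turns out to be less than $1$. If it were positive, the trace of the leading term would vanish on all Poisson brackets, which the geometry of the Slodowy slice rules out. This use of traces of commutators is borrowed from Gabber's proof of involutivity \cite{Ga}. Hence the slope is zero, and this produces the required annihilating ideal.

\emph{Notations and conventions.} Ideals are two-sided unless we say otherwise. For an ideal $J \subset U$ we write $V(J) \subset \g^*$ for the zero set of $\gr J$, so that $V(JJ') = V(J) \cup V(J')$. The symbol $\Ann$ always means the annihilator in $U$. For a character $\lambda : Z \to k$ we put $U_{\lambda} := U/U\ker\lambda$. We use two classical facts freely: simple $U$-modules have central characters, and $U_{\lambda}$ has finite length as a bimodule (see \cite{Ja}).

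\section{The associated variety}

\label{av}

For the applications we allow two kinds of auxiliary data. The first is a symplectic vector space $P$, with Weyl algebra $A(P)$. Put $\A := A(P) \otimes U$, and let $\pr : P^* \times \g^* \to \g^*$ be the projection. The second is a cocharacter $\gamma$ of the adjoint group, which defines a grading $\g = \bigoplus_i \g(i)$. For \eqref{main} it is enough to take $P = 0$ and $\gamma$ trivial.

Filter $\A$ by placing $P$ in degree $1$ and $\g(i)$ in degree $i+2$. The Rees algebra $\A_t := \bigoplus_{n \in \mathbb{Z}} t^nF_n\A$ is generated over $k[t]$ by copies of $P$ and $\g$, subject to
\[ [p,q] = t^2\langle p,q \rangle, \qquad [\xi,\eta] = t^2[\xi,\eta]_{\g}, \qquad [p,\xi] = 0. \]
Thus as an ungraded algebra it does not depend on $\gamma$. It is Noetherian, and $\A_t/t\A_t = k[P^* \times \g^*]$. We denote it by $U_t$ when $P = 0$. An ideal $J \subset U$ is stable under the adjoint group, so its Rees ideal $J_t \subset U_t$ is also independent of $\gamma$.

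A compatible exhaustive filtration on a finitely generated $\A$-module $M$ is \emph{good} if the Rees module $M_t$ is finitely generated over $\A_t$.

\begin{definition}

The \emph{associated variety} $V_{\gamma}(M) \subset P^* \times \g^*$ is the support of $\gr M = M_t/tM_t$, for any good filtration on $M$.

\end{definition}

The usual arguments show that $V_{\gamma}(M)$ is independent of the good filtration, and that $V_{\gamma}(M) = V_{\gamma}(M') \cup V_{\gamma}(M/M')$ for a submodule $M'$. We drop $\gamma$ from the notation when it is trivial. Since $(\Ann M)_t$ kills $M_t$, we have
\begin{equation}\label{easy}
G \cdot \pr V_{\gamma}(M) \subset V(\Ann M).
\end{equation}
The right side lies in $\Nil$ if $Z$ acts on $M$ by a character.

Call $M$ \emph{bounded} if it has a good filtration with $F_nM = 0$ for $n \ll 0$. This is automatic when $\gamma$ is trivial. Submodules of a bounded module are bounded, and a bounded module with empty associated variety is zero.

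\section{Slices}

\label{slices}

Fix $\chi \in \Nil$, with orbit $\OO$ and Slodowy slice $S$, and let $Q$ be the symplectic vector space $T^*_{\chi}\OO$. Let $W$ be the finite $W$-algebra attached to $\chi$, equipped with its Kazhdan filtration, and let $W_t$ be its Rees algebra. One has $F_0W = k$ and $[F_mW,F_nW] \subset F_{m+n-2}W$. The Poisson algebra $\gr W$ is $k[S]$, graded so that $\chi$ is the vertex, and $Z$ embeds in the center of $W$ (see \cite{P} and \cite{GG}). Put $W_{\lambda} := W/W\ker\lambda$. We recall the following facts.

\begin{enumerate}

\item The scheme $\Spec \gr W_{\lambda}$ is a closed Poisson subscheme of $S$ supported in $S \cap \Nil$. By transversality the Poisson structure of $S$ has rank $\dim G \cdot y - \dim \OO$ at $y$. So $\chi$ is the only point of $S \cap \Nil$ at which it vanishes.

\item (Losev; see \cite{L1} and Section 2.3 of \cite{L2}.) Let $\widehat{U}_t$ and $\widehat{W}_t$ be the completions at the point $\chi$ of the fiber $t = 0$, and let $\widehat{A}(Q)_t$ be the completion at the origin of the Rees algebra of $A(Q)$. There is an isomorphism of topological $k[[t]]$-algebras
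\[ \widehat{U}_t \cong \widehat{A}(Q)_t \,\widehat{\otimes}_{k[[t]]}\, \widehat{W}_t \]
which matches the two copies of the Rees algebra of $Z$. Modulo $t$, the augmentation ideal of $k[S]$ cuts out the formal germ of $\OO$.

\item (Losev; see Theorem 1.2.2 and Section 3.4 of \cite{L1}, and Section 3 of \cite{L2}.) For each ideal $\mathfrak{a} \subset W$ there is an ideal $\mathfrak{a}^{\dagger} \subset U$ such that $(\mathfrak{a}^{\dagger})_t$ is the intersection of $U_t$ with the closed ideal $\mathfrak{a}_t\widehat{U}_t$. If $\mathfrak{a}$ is proper and of finite codimension, then $V(\mathfrak{a}^{\dagger}) = \overline{\OO}$.

\item (Ginzburg \cite{Gi}, Losev \cite{L2}.) Whittaker reduction at $\chi$ is an exact functor $\mathcal{B} \mapsto \mathcal{B}_{\dagger}$ from Harish-Chandra $U$-bimodules to $W$-bimodules. It commutes with the action of $Z$ and with extension of the ground field. For an ideal $I \subset U$, one has $(U/I)_{\dagger} \neq 0$ if and only if $\chi \in V(I)$.

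\end{enumerate}

We will also use the standard properties of the completion of $\A_t$ at a point of the fiber $t = 0$: it is Noetherian, its one-sided ideals are closed, and completion is an exact functor on finitely generated modules (see Section 2.4 of \cite{L2}).

\section{Slopes}

\label{slopes}

Choose elements $w_i \in F_{d_i}W_{\lambda}$, with $d_i > 0$ and $1 \leq i \leq r$, whose symbols generate $\gr W_{\lambda}$. Then $F_nW_{\lambda}$ is spanned by the monomials in the $w_i$ of weighted degree at most $n$.

Let $E$ be a division algebra over $k$, equipped with a valuation $v : E^{\times} \to \mathbb{Z}$ which is trivial on $k$ and with a central element $t$ of valuation $1$. Write $\mathcal{O}$ for the valuation ring, and assume that $\mathcal{O}/t^2\mathcal{O}$ is commutative. Then $\kappa := \mathcal{O}/t\mathcal{O}$ is a field, and
\begin{equation}\label{comm}
v(bc - cb) \geq v(b) + v(c) + 2 \qquad \text{for all } b,c \in E.
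\end{equation}
Let $N$ be a vector space over $E$ of finite dimension $m$, on which $W_{\lambda}$ acts by $E$-linear maps. By a \emph{lattice} in $N$ we mean the $\mathcal{O}$-span of a basis. The hypotheses on $E$ pass to the opposite algebra, so in the proofs we may treat $N$ as a right vector space.

\begin{lemma}

Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $E$ is commutative,
\item there is a lattice $L_0$ such that each $t^{d_i}w_i$ preserves $L_0$ and is nilpotent on $L_0/tL_0$.
\end{enumerate}
Then $W_{\lambda}$ preserves a lattice in $N$.

\label{lattice}

\end{lemma}

\begin{proof}

A basis of $N$ determines a homomorphism $\rho : W_{\lambda} \to \Mat_m(E)$. Given a rational number $a \geq 0$, consider the inequalities
\begin{equation}\label{ineq}
v(\rho(w_i)_{pq}) \geq x_p - x_q - ad_i \qquad (1 \leq i \leq r,\ 1 \leq p,q \leq m)
\end{equation}
in rational unknowns $x_1,\dots,x_m$. Form the directed graph which has, for each nonzero entry $\rho(w_i)_{pq}$, an edge from $p$ to $q$ of weight $v(\rho(w_i)_{pq}) + ad_i$. The system is solvable if and only if every cycle has nonnegative weight. Indeed, in that case one can take $x_p$ to be the least weight of a path starting at $p$. Only cycles of length at most $m$ need to be checked. Hence there is a least $a \geq 0$ for which \eqref{ineq} is solvable, and its denominator is at most $m \max_i d_i$. We call it the \emph{slope} of the basis. Since the denominators are bounded, some basis has minimal slope.

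Suppose that \eqref{ineq} holds with $a > 0$. Then $v(\rho(f)_{pq}) \geq x_p - x_q - an$ for all $f \in F_nW_{\lambda}$. For $c \in \mathbb{Q}$ and $b \in E$ with $v(b) \geq c$, let $[b]_c \in \kappa$ be the residue of $t^{-c}b$ if $c$ is an integer, and zero otherwise. Define the \emph{leading matrix} $X_f \in \Mat_m(\kappa)$ of $f \in F_nW_{\lambda}$ by
\[ (X_f)_{pq} := [\rho(f)_{pq}]_{x_p - x_q - an}. \]
It vanishes for $f \in F_{n-1}W_{\lambda}$ because $a > 0$. We thus obtain an algebra homomorphism
\[ X : \gr W_{\lambda} \longrightarrow \Mat_m(\kappa). \]

Our first claim is that \emph{if the matrices $X_{w_i}$ are nilpotent, then some basis has slope less than $a$.} Multiplying the basis vectors by powers of $t$, we may assume that $0 \leq x_p < 1$. Grade $\kappa^m$ by $\mathbb{Q}/\mathbb{Z}$, with the $p^{\text{th}}$ basis vector in degree $x_p$. The $X_{w_i}$ are homogeneous, nilpotent, and commute with each other, so they are strictly upper triangular in some homogeneous basis. The change of basis is block diagonal, with blocks indexed by the values of $x_p$. Lift it to a block diagonal element of $\GL_m(\mathcal{O})$. In the resulting basis of $N$, suitably ordered, \eqref{ineq} still holds and is strict whenever $p \geq q$. Every cycle contains an edge with $p \geq q$, so every cycle has positive weight. Therefore $a$ can be decreased, which proves the claim.

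Our second claim is that \emph{the matrices $X_{w_i}$ are nilpotent if $a < 1$ or if $E$ is commutative.} For $f \in F_nW_{\lambda}$ and $g \in F_{n'}W_{\lambda}$ we have
\[ \sum_p \rho([f,g])_{pp} = \sum_{p,q} \bigl( \rho(f)_{pq}\rho(g)_{qp} - \rho(g)_{qp}\rho(f)_{pq} \bigr). \]
This is zero if $E$ is commutative. In general it has valuation at least $2 - a(n+n')$ by \eqref{comm}, and for $a < 1$ that number is strictly greater than $-a(n+n'-2)$. The class of $[f,g]$ in $\gr_{n+n'-2}W_{\lambda}$ is the Poisson bracket of the symbols of $f$ and $g$. So in both cases
\[ \tr X_{\{f,g\}} = 0 \qquad \text{for all } f,g \in \gr W_{\lambda}. \]
Let $y_1,\dots,y_s$ be the points in the support of the $\overline{\kappa} \otimes_k \gr W_{\lambda}$-module $\overline{\kappa}^m$, and let $m_1,\dots,m_s > 0$ be their multiplicities. We have shown that
\[ \sum_j m_j \{f,g\}(y_j) = 0, \]
and by bilinearity this holds for all $f,g \in \overline{\kappa} \otimes_k \gr W_{\lambda}$. Fix $j$, and replace $f$ by a function which has the same $1$-jet at $y_j$ and zero $1$-jet at the other points. Since the characteristic is zero, we find that every Poisson bracket vanishes at $y_j$. By property 1 of Section \ref{slices}, each $y_j$ is the vertex. The symbols of the $w_i$ vanish there, which proves the claim.

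In case (b), a basis of $L_0$ satisfies \eqref{ineq} with $a = 1$ and all $x_p = 0$, and the $X_{w_i}$ are nilpotent. So the minimal slope is less than $1$ by the first claim. In either case the two claims now show that the minimal slope cannot be positive. Thus \eqref{ineq} holds with $a = 0$ in some basis. Because $v$ takes integer values, it remains true when each $x_p$ is replaced by its integer part. After rescaling the basis by powers of $t$, all of the $\rho(w_i)$ have entries in $\mathcal{O}$.

\end{proof}

\begin{lemma}

If $W_{\lambda}$ preserves a lattice $L \subset N$, then $\mathfrak{b}L \subset tL$ for some ideal $\mathfrak{b} \subset W_{\lambda}$ of finite codimension over $k$.

\label{ideal}

\end{lemma}

\begin{proof}

The action on $L/tL$ is given by a homomorphism $\sigma : W_{\lambda} \to \Mat_m(\kappa_0)$, where $\kappa_0 \subset \kappa$ is a finitely generated field extension of $k$. By case (a) of Lemma \ref{lattice}, each trace $\tr \sigma(w)$ is integral for every discrete valuation of $\kappa_0$ which is trivial on $k$. An element transcendental over $k$ has a pole at some such valuation. Hence all of these traces lie in $k$.

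Let $\mathfrak{c}$ be the ideal of those $w$ such that $\tr \sigma(wu) = 0$ for all $u \in W_{\lambda}$. Choose $u_1,\dots,u_l$ whose images span $\kappa_0 \cdot \sigma(W_{\lambda})$ over $\kappa_0$. Then $\mathfrak{c}$ is the kernel of the map $W_{\lambda} \to k^l$ sending $w$ to $(\tr \sigma(wu_j))_j$, so it has finite codimension. The span $\kappa_0 \cdot \sigma(\mathfrak{c})$ is closed under multiplication and consists of matrices of trace zero. It therefore consists of nilpotent matrices, and its $m^{\text{th}}$ power vanishes. We can take $\mathfrak{b} = \mathfrak{c}^m$, which has finite codimension because $W_{\lambda}$ is Noetherian.

\end{proof}

\section{The theorem}

Resume the notation of Section \ref{av}.

\begin{theorem}

\leavevmode
\begin{enumerate}[(i)]
\item Let $M$ be a bounded finitely generated $\A$-module on which $Z$ acts by a character. Then
\[ V(\Ann M) = \overline{G \cdot \pr V_{\gamma}(M)}. \]
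\item If $M$ is a simple $U$-module, then every irreducible component of $V(M)$ meets $\OO(M)$.
\item Formula \eqref{main} holds for every finitely generated $U$-module $M$.
\end{enumerate}

\label{theorem}

\end{theorem}

\begin{remark}

In (i) the set $G \cdot \pr V_{\gamma}(M)$ is a finite union of orbits. So the assertion is that $\pr V_{\gamma}(M)$ meets every orbit which is open in $V(\Ann M)$, and we will apply it in this form. Part (ii), together with Gabber's involutivity theorem \cite{Ga}, says that each component of $V(M)$ is the closure of a coisotropic subvariety of $\OO(M)$. Taking dimensions gives back the Gabber--Joseph inequality for $M$.

\end{remark}

\begin{example}

The intersection with $\Nil$ cannot be dropped from \eqref{main}. Take $G = \SL_2$, let $c \in Z$ be the Casimir element and $e \in \g$ a root vector, and put $M = U/U(c-e)$. Then $\gr M = k[\Nil]$, so that $V(M) = \Nil$. For a nonzero polynomial $\varphi$, the elements $\varphi(c)$ and $\varphi(e)$ have the same image in $M$, and this image is nonzero because $e$ is not nilpotent in $k[\Nil]$. Every nonzero ideal of $U$ meets $Z$ nontrivially. Hence $\Ann M = 0$ and $V(\Ann M) = \g^*$.

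\end{example}

\begin{proof}[Proof of the theorem]

Let $M$ be a finitely generated $\A$-module on which $Z$ acts by $\lambda$, and let $C$ be an irreducible component of $V_{\gamma}(M)$. By \eqref{easy} there is a nilpotent orbit $\OO$ such that $C \cap \pr^{-1}(\OO)$ is open and dense in $C$. Most of the proof is devoted to the following assertion:
\begin{equation}\label{star}
\text{there is an ideal } J \subset U \text{ such that } V(J) = \overline{\OO} \text{ and } C \not\subset V_{\gamma}(JM).
\end{equation}
We first construct a vector space $N$ as in Section \ref{slopes}, then use it to find $J$, and finally deduce (i)--(iii).

Choose a smooth closed point $x$ of the reduced variety $V_{\gamma}(M)$ which lies in $C \cap \pr^{-1}(\OO)$, and apply Section \ref{slices} to $\chi := \pr(x)$. After translating the generators of $A(P)$ by constants, property 2 identifies the completion of $\A_t$ at $x$ with
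\[ \widehat{\A} = \widehat{A}(P \oplus Q)_t \,\widehat{\otimes}_{k[[t]]}\, \widehat{W}_t. \]
Fix a good filtration on $M$, and let $\widehat{M}$ be the completion of $M_t$ at $x$. It has no $t$-torsion, and the support of $\widehat{M}/t\widehat{M}$ is the formal germ $\widehat{C}$ of $C$. The augmentation ideal of $k[S]$ vanishes on $\widehat{C}$. This has two consequences: that ideal acts nilpotently on $\widehat{M}/t\widehat{M}$, and the functions in $P \oplus Q$ span the cotangent space $T^*_xC$.

Choose a subspace $P_0 \subset P \oplus Q$ which maps isomorphically onto $T^*_xC$. Let $B \subset \widehat{A}(P \oplus Q)_t$ be the closed subalgebra generated by $t$ and $P_0$. It is $t$-adically complete without $t$-torsion, and $B/tB = k[[P_0]]$ maps isomorphically onto the ring of functions on $\widehat{C}$. In particular $B$ is a Noetherian domain. The module $\widehat{M}/t\widehat{M}$ is finitely generated of positive rank over $B/tB$, so $\widehat{M}$ is finitely generated over $B$.

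Let $E$ be the division algebra of fractions of $B$. Since $B/tB$ is a domain, the $t$-adic order on $B$ extends to a valuation on $E$. Its valuation ring $\mathcal{O}$ consists of the fractions $s^{-1}b$ with $b \in B$ and $s \in B \setminus tB$. The ring $B/t^2B$ is commutative, hence so is $\mathcal{O}/t^2\mathcal{O}$. Put
\[ N := E \otimes_B \widehat{M}. \]
The kernel of $\widehat{M} \to N$ is the $B$-torsion submodule. Because $\widehat{M}$ has no $t$-torsion, each element of this kernel is killed by an element of $B \setminus tB$. Thus \emph{if a $B$-submodule $\widehat{M}' \subset \widehat{M}$ maps to zero in $N$, then $\widehat{M}'/t\widehat{M}'$ is a torsion $k[[P_0]]$-module.} In particular $N \neq 0$.

The action of $W_t$ on $\widehat{M}$ commutes with $B$, so $W_t[t^{-1}] = W[t,t^{-1}]$ acts $E$-linearly on $N$. By property 2 the action of $W$ factors through $W_{\lambda}$. Let $L_0 \subset N$ be the $\mathcal{O}$-span of the image of $\widehat{M}$. It is a lattice preserved by the elements $t^{d_i}w_i$. These elements are nilpotent on $L_0/tL_0$, since they are nilpotent on $\widehat{M}/t\widehat{M}$. Lemmas \ref{lattice} and \ref{ideal} now provide a $W_{\lambda}$-stable lattice $L$ and an ideal $\mathfrak{b} \subset W_{\lambda}$ of finite codimension such that $\mathfrak{b}L \subset tL$. This ideal is proper because $N \neq 0$.

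Let $\mathfrak{a}_n \subset W$ be the preimage of $\mathfrak{b}^n$, a proper ideal of finite codimension. The ideals $\mathfrak{a}_n^{\dagger}$ form a descending chain and contain $\ker \lambda$. As $U_{\lambda}$ has finite length, they are all equal to one ideal $J$ for $n \gg 0$. Property 3 gives $V(J) = \overline{\OO}$.

The submodule $J_tM_t \subset M_t$ is the Rees module of a good filtration on $JM$. Let $\widehat{M}' \subset \widehat{M}$ be its completion. For every $n$, the two-sided ideal $(\mathfrak{a}_n)_t\widehat{\A}$ contains $J_t$, so that $\widehat{M}' \subset (\mathfrak{a}_n)_t\widehat{M}$. Choose $c$ with $L_0 \subset t^{-c}L$. Only nonnegative powers of $t$ occur in $(\mathfrak{a}_n)_t$, so the image of $\widehat{M}'$ in $N$ is contained in
\[ \mathfrak{b}^nt^{-c}L \subset t^{n-c}L \]
for every $n$. This image is therefore zero, and $\widehat{M}'/t\widehat{M}'$ is a finitely generated torsion $k[[P_0]]$-module. Its support is the formal germ of $V_{\gamma}(JM)$ at $x$, which is thus a proper closed subset of $\widehat{C}$. This proves \eqref{star}.

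We prove (i) by Noetherian induction on $V_{\gamma}(M)$. Write $Y$ for the closure of $G \cdot \pr V_{\gamma}(M)$. By \eqref{easy} it suffices to show that $V(\Ann M) \subset Y$. If $V_{\gamma}(M)$ is empty, then $M = 0$ by boundedness. Otherwise choose a component $C$ and an ideal $J$ as in \eqref{star}. Then $V(J) \subset Y$, and the induction hypothesis applied to $JM$ gives $V(\Ann JM) \subset Y$. The product $(\Ann JM) \cdot J$ kills $M$, and (i) follows.

If $M$ is a simple $U$-module, then \eqref{star} forces $JM = 0$. Hence $V(\Ann M) \subset \overline{\OO}$, and \eqref{easy} gives the opposite inclusion. Thus $\OO = \OO(M)$ for every choice of $C$, which is (ii).

It remains to prove (iii). One inclusion is \eqref{easy}. For the other, call a nonzero module \emph{prime} if all of its nonzero submodules have the same annihilator. A nonzero submodule with maximal annihilator is prime, so $M$ has a finite filtration with prime subquotients. The product of their annihilators kills $M$. We may therefore assume that $M$ is prime. Put $I = \Ann M$ and $R = Z/(I \cap Z)$. Then $R$ is a domain, and $M$ and $U/I$ are torsion-free over $R$. Let $K$ be an algebraic closure of the fraction field of $R$. The module $M_K := K \otimes_R M$ over $K \otimes_k U$ has a central character, and it is faithful over $K \otimes_R U/I$. It is a quotient of $K \otimes_k M$, so $V(M_K)$ is contained in the base change of $V(M)$.

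Let $\chi \in V(I) \cap \Nil$. By property 4, the reduction $(U/I)_{\dagger}$ at $\chi$ is nonzero and torsion-free over $R$, and
\[ (K \otimes_R U/I)_{\dagger} = K \otimes_R (U/I)_{\dagger} \neq 0. \]
Hence $\chi \in V(\Ann M_K)$. By (i) over the field $K$, the point $\chi$ lies in the closure of a nilpotent orbit which meets $V(M_K)$. This orbit is defined over $k$, and so it meets $V(M)$.

\end{proof}

\section{Consequences}

We begin with the question raised in the introduction. Let $\Theta$ be the functor of translation from the trivial central character to the most singular one and back again. It is the projective functor which takes the dominant Verma module to the big projective.

\begin{corollary}

Let $M$ be a finitely generated $U$-module with trivial central character. Then $\Theta M \neq 0$ if and only if $V(M)$ contains a regular nilpotent element.

\end{corollary}

\begin{proof}

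Suppose that $\Theta M \neq 0$, so that the translation $M'$ of $M$ to the most singular central character is nonzero. Let $M''$ be a simple quotient of $M'$. The corresponding central quotient of $U$ is a simple ring, so $\OO(M'')$ is the regular orbit. By the theorem this orbit meets $V(M'') \subset V(M)$.

Conversely, let $U_0$ denote the central quotient of $U$ at the trivial character. The image of the counit $\Theta U_0 \to U_0$ is a nonzero ideal $I$, and the image of the counit $\Theta M \to M$ is $IM$. If $\Theta M = 0$ then $IM = 0$. Since $\gr U_0 = k[\Nil]$ is a domain, $V(\Ann M)$ is then a proper closed $G$-stable subset of $\Nil$, and it contains no regular element.

\end{proof}

Write $\mu$ for the moment map from the cotangent bundle of the flag variety to $\Nil$. The singular support of a quasi-coherent $\mathscr{D}$-module means the union of the singular supports of its coherent submodules.

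\begin{corollary}

Let $\mathscr{F}$ be a quasi-coherent twisted $\mathscr{D}$-module on the flag variety, with regular dominant twist, and let $Y \subset \Nil$ be closed and $G$-stable. Then $\SSupp(\mathscr{F}) \subset \mu^{-1}(Y)$ if and only if $V(\Ann \Gamma(\mathscr{F})) \subset Y$.

\label{flag}

\end{corollary}

\begin{proof}

For coherent $\mathscr{F}$ one has $V(\Gamma(\mathscr{F})) = \mu(\SSupp(\mathscr{F}))$ by \cite{BB}, and the theorem applies. In general $\Ann \Gamma(\mathscr{F})$ is the intersection of the annihilators attached to the coherent submodules. By the finite length of $U_{\lambda}$, it is the intersection of finitely many of them.

\end{proof}

Dhillon and F{\ae}rgeman show that the second condition in Corollary \ref{flag} holds if and only if the pullback of $\mathscr{F}$ to $G$ is killed by generalized Whittaker averaging on the right, for every nilpotent element outside $Y$ (see Section 1.8 of \cite{DF}). They prove that it is equivalent to the first condition when $\mathscr{F}$ is holonomic, and expect this to be so in general. The corollary proves that it is.

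Next we turn to branching. Let $\h \subset \g$ be a subalgebra which is graded with respect to $\gamma$ and contains $\g(i)$ for all $i \leq -2$. Let $\psi$ be a character of $\h$ which vanishes on $\g(i)$ for all $i < -2$. Define $\chi_{\psi} \in \g^*$ to agree with $\psi$ on $\g(-2)$ and to vanish on the other graded pieces. When $\gamma$ is trivial, $\h$ and $\psi$ are arbitrary and $\chi_{\psi} = 0$.

\begin{corollary}

If $\pi$ is a simple $U$-module and $\Hom_{\h}(\pi,\psi) \neq 0$, then $\OO(\pi)$ meets $\chi_{\psi} + \h^{\perp}$.

\label{dist}

\end{corollary}

\begin{proof}

Let $\ell$ be a nonzero element of $\Hom_{\h}(\pi,\psi)$, and let $M \subset \pi^*$ be the submodule which it generates. An ideal $I$ kills $M$ if and only if $\ell$ vanishes on $I^{\top}\pi$, where $\top$ is the antipode. Since $\pi$ is simple, this means that $I^{\top}\pi = 0$. Thus $\Ann M = (\Ann \pi)^{\top}$. In particular $M$ has a central character, and $V(\Ann M) = \overline{\OO(\pi)}$ because nilpotent orbits are stable under scaling.

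Filter $M$ by $F_nM = F_nU \cdot \ell$. The subspace $\g(i)$ kills $\ell$ for $i < -2$ and acts on it by scalars for $i = -2$, while the other $\g(i)$ have positive degree. By the Poincar\'e--Birkhoff--Witt theorem $F_nM = 0$ for $n < 0$, so $M$ is bounded. For homogeneous $\xi \in \h$, the element $\xi + \psi(\xi)$ kills $\ell$ and has symbol $\xi + \chi_{\psi}(\xi)$. Therefore $V_{\gamma}(M) \subset -\chi_{\psi} + \h^{\perp}$. Now apply part (i) of the theorem and change sign.

\end{proof}

For Whittaker functionals, the condition $\chi_{\psi} \in \overline{\OO(\pi)}$ goes back to Matumoto \cite{M}. The spherical case of Corollary \ref{dist}, with a twisted version, is due to Gourevitch and Sayag \cite{GS}.

A homomorphism $\g \to \mathfrak{sp}(P)$ gives a map $\Phi : U \to A(P)$ which sends $\g$ to quadratic elements. Taking symbols, we get the moment map $\mu_P : P^* \to \g^*$.

\begin{corollary}

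If a simple $U$-module $\pi$ is a quotient of the restriction along $\Phi$ of an $A(P)$-module, then $\OO(\pi)$ meets the image of $\mu_P$.

\label{weyl}

\end{corollary}

\begin{proof}

Let $T : \omega \to \pi$ be the surjection. The space $\Hom_k(\omega,\pi)$ is a module over $A(P)^{\mathrm{op}} \otimes U$, and $A(P)^{\mathrm{op}}$ is the Weyl algebra of the opposite symplectic form. Let $M$ be the submodule generated by $T$. Since $T$ is surjective, $\Ann M = \Ann \pi$. The relations $\xi \circ T = T \circ \Phi(\xi)$ for $\xi \in \g$ show that $V(M)$ lies in the graph of $\mu_P$. Apply part (i) of the theorem with $\gamma$ trivial.

\end{proof}

Finally, take $k = \mathbb{C}$. The Harish-Chandra module of an irreducible Casselman--Wallach representation $\pi$ of a real reductive group is a finite direct sum of simple $U$-modules. We write $\OO(\pi)$ for the union of their orbits, which is a single orbit if the group acts on $\g$ by inner automorphisms.

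\begin{corollary}

Let $\pi$, $\pi'$, and $\tau$ denote irreducible Casselman--Wallach representations.
\begin{enumerate}[(i)]
\item Let $H_{\mathbb{R}} \subset G_{\mathbb{R}}$ be real reductive groups, acting on $\tau$ and $\pi$ respectively, and let $\h \subset \g$ be their complexified Lie algebras. If there is a nonzero continuous $H_{\mathbb{R}}$-map $\pi \to \tau$, then $\xi|_{\h} \in \OO(\tau)$ for some $\xi \in \OO(\pi)$.
\item Suppose that $\pi$ and $\pi'$ are matched by the theta correspondence of a real reductive dual pair. Then there is a vector in the complexified symplectic space whose images under the two moment maps lie in $\OO(\pi)$ and $\OO(\pi')$.
\end{enumerate}

\end{corollary}

\begin{proof}

In (i) we have a nonzero continuous invariant pairing between $\pi$ and the contragredient of $\tau$. By density it is nonzero on the product of some pair of simple summands of their Harish-Chandra modules. Apply Corollary \ref{dist} to the diagonal copy of $\h$ in $\g \oplus \h$, with $\gamma$ trivial.

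In (ii) the Fock model of the oscillator representation is a module over the Weyl algebra. It surjects onto some simple summand of the Harish-Chandra module of $\pi \boxtimes \pi'$, so Corollary \ref{weyl} applies.

\end{proof}

Part (ii) sharpens Przebinda's relation between the closures of the two orbits \cite{Pr}. For pairs of type II see also \cite{GS}. To illustrate it, take an orthogonal-symplectic pair, for which the moment maps are $T \mapsto T^*T$ and $T \mapsto TT^*$. List the sizes of the Jordan blocks of $\OO(\pi)$ and $\OO(\pi')$ in decreasing order, padded by zeros. By Flanders' theorem on the elementary divisors of $AB$ and $BA$ \cite{F}, corresponding entries of the two lists differ by at most $1$.

\end{document}
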